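# An Optimal Load Distribution for Generalized Balls into Bins

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balls arrive by a Poisson process on an arbitrary known hypergraph, and each may be placed only in an incident bin. We show that a single distribution $\mathrm{Sol}$, with mean $1$ and a doubly exponential tail, measures the cost of deciding online. For every rule that matches balls to bins in hindsight, there is an online algorithm with exactly the same marginals whose loads are dominated by independent copies of $\mathrm{Sol}$. A bin that is matched with probability $x$ gets a load below $\mathrm{Bern}(x)\cdot\mathrm{Sol}$ in convex order. The distribution is best possible for all convex and concave objectives at once. Its mass at zero gives the optimal ratio $1-\mathrm e^{1-\mathrm e}$ for Online Stochastic Matching (Dütting et al., 2026), and its tail gives the power of two choices (Azar et al., 1994). As applications, we show that the optimal competitive ratio on hypergraphs with $n$ bins is $\log_2\ln n\pm O(1)$ for the maximum load, and $(1+o(1))\log_2p$ for the $\ell_p$ norm as $p\to\infty$.

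## 1 Introduction

In 1994, Azar, Broder, Karlin, and Upfal [2] found that giving each of $n$ balls two random choices among $n$ bins brings the maximum load down to $\log_2\ln n+O(1)$. Their argument depends on the symmetry of the choices. Only recently did Bansal, Prabhu, Singla, and Sundaram [4] obtain an $O(\log\log n)$-competitive algorithm when the two choices form a random edge of an arbitrary known graph. They also showed that Greedy can lose a nearly logarithmic factor there.

A second line of research began with the Online Stochastic Matching problem of Feldman, Mehta, Mirrokni, and Muthukrishnan [8], where the goal is to leave few bins empty. Dütting, Feldman, and Molina [7] proved that its optimal competitive ratio is $1-\mathrm e^{1-\mathrm e}\approx0.82$, meeting an impossibility result of Chierichetti, Giacchini, Panconesi, and Vattani [6].

Huang, Lin, Lou, Xiang, and Yang [10] placed both problems in one framework, Generalized Balls into Bins, which asks for bounds on $\mathbf E f(L_v)$ for convex or concave functions $f$ of a bin's load $L_v$. Their main results concern two-choice balls and are stated in terms of degrees. They asked for effective algorithms with mixed numbers of choices, and for bounds that reflect the global structure of the instance. Degrees alone cannot certify a maximum load of order below $\log n/\log\log n$.

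This paper determines the best load distribution that an online algorithm can guarantee relative to a matching chosen in hindsight, with no assumption on the choices.

### 1.1 Conceptual Contribution

We describe an instance by what can be done in hindsight. Take any rule that sees all the balls and matches some of them to distinct bins. We require the online algorithm to send to each bin the same expected number of balls of each type. It cannot avoid collisions, and the question is how spread out its loads must be.

Independent rounding gives a bin of expected load $1$ the distribution $\mathrm{Poisson}(1)$. The optimal replacement is defined as follows. Let
$$\beta(z)=z+(1-z)\ln(1-z)=\sum_{k\ge2}\frac{z^k}{k(k-1)},\tag{1}$$
and solve
$$q_0\equiv1,\qquad q_c(0)=0,\qquad q_c'=\beta(q_{c-1})-\beta(q_c)\quad(c\ge1).\tag{2}$$
The *soliton load distribution* is given by $\Pr[\mathrm{Sol}\ge c]=q_c(1)$. System (2) is the fluid limit of Greedy [17] when a ball has $k$ uniform choices with probability $\frac1{k(k-1)}$, which is Luby's ideal soliton distribution [14]. We write $\mathrm{Sol}(x)$ for the distribution that draws from $\mathrm{Sol}$ with probability $x$ and is $0$ otherwise.

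### 1.2 Technical Contribution

**One distribution for all objectives.** Our main result holds for every bin, without amortization.

**Informal Theorem 1** (Theorems 5.2 and 5.3). *Every hindsight matching can be simulated online with the same marginals. The loads are dominated by independent copies of $\mathrm{Sol}$, and a bin matched with probability $x$ has a load below $\mathrm{Sol}(x)$ in convex order. Any other distribution with this property is above $\mathrm{Sol}$ in convex order.*

The table shows the guarantees for $x=1$. The numerical values for $\mathrm{Sol}$ in the two middle rows are not used in the proofs.

| | Quantity | Independent rounding | $\mathrm{Sol}$ (optimal) |
|---|---|---|---|
| Matching | $\mathbf E\min\{L,1\}$ | $0.63$ | $1-\mathrm e^{1-\mathrm e}\approx0.82$ |
| Completion time | $\mathbf E(L^2+L)/2$ | $1.5$ | $\approx1.18$ |
| Softmax | $\mathbf E\,\mathrm e^L$ | $5.57$ | $\approx3.27$ |
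| Tail | $\Pr[L\ge c]$ | $\exp(-\Theta(c\log c))$ | $\exp(-\Theta(2^c))$ |

The first row recovers the theorem of [7] and its extension to edge weights with free disposal by Afshinmehr and Ashuri [1]. Those results concern the first ball a bin receives, or its heaviest one. Informal Theorem 1 determines the whole distribution.

**Sharp bounds for load balancing.** When all balls must be allocated, the offline optimum may put many balls in one bin. We obtain asymptotically exact answers in this case.

**Informal Theorem 2** (Theorems 6.1 and 6.2, Corollary 6.3). *If the offline maximum load is at most $b$ with constant probability, an online algorithm has expected maximum load at most*
$$\frac{\ln(1+\frac{\ln n}{b})}{\ln(1+\frac1b)}+O(b).$$
*This is tight up to a factor $1+o(1)$ for all $b\le(\ln n)^{1-\Omega(1)}$. The optimal competitive ratio is $\log_2\ln n\pm O(1)$.*

Thus the complete graph of Azar et al. is the hardest of all hypergraphs, up to an additive constant in the ratio. The bound of [4] applies to graphs and determines the ratio up to a constant factor.

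**Informal Theorem 3** (Theorem 6.6). *The optimal competitive ratio for $(\mathbf E\sum_vL_v^p)^{1/p}$ is $(1+o(1))\log_2p$.*

Independent rounding gives only $\Theta(p/\log p)$.

**Sampling ranks and padding.** We start from the duality of [7], which replaces random arrivals and fixed capacities by fixed supplies and independent random capacities. The policy of [7] follows the posterior of one hidden capacity vector, and learns a bin's capacity when its first ball arrives.

We instead draw new capacities at every arrival. A bin at load $c$ draws from the quantiles between $q_{c+1}$ and $q_c$, so fuller bins look smaller. These draws have the distribution required by the duality if the loads are independent and follow (2). We enforce this by adding dummy balls.

Padding has precedents. Huang et al. [10] add artificial marks. Feldman and Molina [9] set aside free vertices at a complementary rate so that availabilities are independent, which is a two-state version of our device. The new steps are the rank intervals for all load levels, the convex-order comparison that accounts for the dummy balls, and the sharp upper and lower bounds for load balancing.

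### 1.3 Future Directions

**Exact ratios for a fixed cost.** Our distribution is exactly optimal relative to hindsight matchings. Against unrestricted hindsight allocations, our ratios are sharp only asymptotically. For completion time, Section 6.2 gives a lower bound of $1.179$, while [10] gives an upper bound of $1.435$.

**Non-homogeneous arrivals.** We use the same flow rule at all times, which requires constant arrival rates. We do not know whether time-varying rates admit a single optimal distribution.

### 1.4 Other Related Work

**Balls into Bins.** Kenthapadi and Panigrahy [12] analyzed Greedy on regular graphs. For the heavily loaded graphical process, see [19, 3, 18].

**Online Stochastic Matching.** Before [7], the best ratio was $0.716$ [11]. Xu [21] gave another proof of the optimal ratio. Algorithms based on conditional expectations of offline solutions appear in [20, 13], and two-way online rounding appears in [5].

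## 2 Preliminaries

Let $z^+=\max\{z,0\}$ and $\|X\|_p=(\mathbf E|X|^p)^{1/p}$. Let $\mathrm{Gamma}(b)$ be the distribution of a sum of $b$ independent unit exponentials.

For integrable random variables on $\mathbb Z_{\ge0}$, write $X\le_{\mathrm{cx}}Y$ if $\mathbf EX=\mathbf EY$ and $\mathbf E(X-c)^+\le\mathbf E(Y-c)^+$ for all integers $c\ge1$. Equivalently, $\mathbf Ef(X)\le\mathbf Ef(Y)$ for every convex $f$, with the reverse inequality for every concave $f$. This is the second-order dominance $X\succeq Y$ of [10] in the case of equal means.

**Fact 2.1** (Comonotone bound [16]). *Suppose $A_k\le_{\mathrm{cx}}B_k$ for $k=1,\dots,M$, where the $A_k$ are arbitrarily dependent and the $B_k$ are non-increasing functions of one uniform random variable. Then $\sum_kA_k\le_{\mathrm{cx}}\sum_kB_k$.*

## 3 Model of Hindsight Allocations and Flow Rules

An instance has a set $V$ of $n$ bins and a finite set $E$ of ball types. Each type $e$ has a nonempty set of incident bins, and we write $e\sim v$ for incidence. Balls of type $e$ arrive during $[0,1]$ by an independent Poisson process of known rate $\lambda_e>0$. Let $N_e$ be their number.

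An online algorithm immediately allocates each ball to an incident bin or skips it. The objectives in Section 6 forbid skipping. We write $L_v$ for the final load of bin $v$, and $L_v(S)$ for the part due to types in $S\subseteq E$.

A *hindsight allocation* is a possibly randomized rule that decides after seeing all arrivals. It has *capacity $b$* if it never puts more than $b$ balls in a bin. It is a *hindsight matching* if $b=1$. The *marginal* $x_{ev}$ of an allocation is the expected number of balls of type $e$ that it puts in bin $v$.

A *capacity profile* is a non-decreasing function $Q:[0,1)\to\mathbb R_{\ge0}$ with $Q(z)=O(1+\ln\frac1{1-z})$. The quantile function of $\mathrm{Gamma}(b)$ is an example, which we call the $\mathrm{Gamma}(b)$ profile.

Given a profile $Q_v$ for each bin, a *flow rule* measurably maps each vector of *ranks* $U\in[0,1)^V$ to numbers $F_{ev}(U)\ge0$, for $e\sim v$, such that
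$$\sum_vF_{ev}(U)\le\lambda_e,\qquad\sum_eF_{ev}(U)\le Q_v(U_v).$$
Its marginals are $\mathbf EF_{ev}(U)$ under independent uniform ranks.

For real weights $a=(a_{ev})$, supplies $s$, and capacities $\kappa$, define
$$G_a(s,\kappa)=\max\Big\{\langle a,F\rangle:\ F\ge0,\ \sum_vF_{ev}\le s_e,\ \sum_eF_{ev}\le\kappa_v\Big\}.$$

**Lemma 3.1** (Duality). *Let $b\ge1$ be an integer, and let $X_v\sim\mathrm{Gamma}(b)$ be independent.*

1. *For all weights $a$, we have $\mathbf E\,G_a(N,b\mathbf 1)=\mathbf E\,G_a(\lambda,X)$.*
2. *Every hindsight allocation with capacity $b$ has the same marginals as some flow rule with the $\mathrm{Gamma}(b)$ profile.*

The case $b=1$ is due to Dütting, Feldman, and Molina [7], and the general case follows from it by copying bins. Appendix A gives a different, self-contained proof. It shows that the optimal bases of the two linear programs have the same distribution.

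## 4 Sample-and-Pad Algorithm

### 4.1 Reference Process

For any profile $Q$, let $\beta(z)=\int_0^zQ$, and define $q_c(t)$ by (2). Let
$$I_c(t)=[q_{c+1}(t),\,q_c(t)].$$
Let $r_c(t)$ be the average of $Q$ over $I_c(t)$, or its value there if the interval is a point. The *reference process* $Z(t)$ starts at $0$ and moves from $c$ to $c+1$ at rate $r_c(t)$.

**Lemma 4.1.** *System (2) has a unique solution for $t\ge0$. Each $q_c$ is non-decreasing, and $1>q_1\ge q_2\ge\dots\ge0$. The rates satisfy $r_0\ge r_1\ge\cdots$ and are bounded on bounded time intervals. Moreover, $\Pr[Z(t)\ge c]=q_c(t)$.*

*Proof.* The function $\beta$ is non-decreasing, and it is Lipschitz away from $1$. For $y=1-q_1$, we have
$$-y'=\int_{1-y}^1Q=O\big(y(1+\ln(1/y))\big),$$
so $y$ does not vanish in finite time.

For $c\ge2$, the constant $0$ is a subsolution of the equation for $q_c$, and the non-decreasing function $q_{c-1}$ is a supersolution. Hence $0\le q_c\le q_{c-1}$ and $q_c'\ge0$. The claims about the rates follow because $Q$ is monotone and $q_1<1$.

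Finally, put $p_c=q_c-q_{c+1}$. Then $r_cp_c=q_{c+1}'$. Thus $p_0'=-r_0p_0$ and $p_c'=r_{c-1}p_{c-1}-r_cp_c$ for $c\ge1$. These are the forward equations of $Z$. ∎

Telescoping (2) gives an identity that we use repeatedly:
$$s_c(t):=\mathbf E(Z(t)-c)^+=\sum_{j>c}q_j(t)=\int_0^t\beta(q_c(t'))\,dt'.\tag{3}$$

### 4.2 Online Allocation

Fix a flow rule $F$ with marginals $x$. A subscript $v$ indicates objects defined from the profile $Q_v$.

> **Sample-and-Pad Algorithm**
>
> Keep a counter $Z_v$, initially $0$, for each bin. To *sample ranks* at time $t$, draw each $U_v$ independently and uniformly from $I_{v,Z_v}(t)$. Let $W_{ev}(t)$ be the expectation of $F_{ev}(U)$ over such a sample, given the counters.
>
> 1. When a ball of type $e$ arrives, sample ranks. Allocate the ball to bin $v$ with probability $F_{ev}(U)/\lambda_e$, and increment $Z_v$. With the remaining probability, skip it.
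> 2. For each bin $v$, also increment $Z_v$ at rate $r_{v,Z_v}(t)-\sum_eW_{ev}(t)$. These increments are *dummy balls*.

The dummy rate is non-negative, as we see by averaging the constraint $\sum_eF_{ev}(U)\le Q_v(U_v)$.

**Theorem 4.2.** *Over any bounded time horizon:*

1. *The counters are independent reference processes, and each load is at most its counter.*
2. *Balls of type $e$ enter bin $v$ at conditional rate $W_{ev}(t)$. At every time $t$,*
$$\sum_eW_{ev}(t)\le r_{v,Z_v(t)}(t),\qquad\mathbf EW_{ev}(t)=x_{ev}.$$

*Proof.* Real and dummy balls together increment $Z_v$ at rate exactly $r_{v,Z_v}(t)$, whatever the other counters are. No two counters change at once. The vector of counters is therefore a Markov chain with the same bounded transition rates as a vector of independent reference processes. This proves part 1.

By Lemma 4.1, the probability that $Z_v(t)=c$ is the length of $I_{v,c}(t)$. Hence ranks sampled at time $t$ are, unconditionally, independent and uniform on $[0,1]$. This gives $\mathbf EW_{ev}(t)=x_{ev}$. The other claims hold by construction. ∎

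## 5 Optimal Load Distribution

This section uses the $\mathrm{Gamma}(1)$ profile $Q(z)=\ln\frac1{1-z}$. Then $\beta$ is given by (1), and $Z(1)\sim\mathrm{Sol}$. Direct calculation gives
$$q_1(t)=1-\exp(1-\mathrm e^t),\qquad r_0(t)=\mathrm e^t,\qquad\mathbf EZ(t)=t.$$

### 5.1 Properties of the Distribution

**Lemma 5.1.** *For $0\le t\le1$ and $c\ge1$, we have $q_{c+1}\le q_c/2$ and $r_{c+1}\le r_c/2$. For $c\ge2$,*
$$\exp(-2^{c+2})\le\Pr[\mathrm{Sol}\ge c]\le\exp(-2^{c-2}).$$

*Proof.* Since $q_1$ is concave, $q_1(t)\ge0.82\,t$. Therefore $q_2(t)\le t-q_1(t)\le0.18\,t$.

By (1), $z^2/2\le\beta(z)\le z^2$. Then (3) gives $q_{c+1}\le q_c^2$. Together, these bounds prove $q_{c+1}\le q_c/2$ and the upper tail bound.

For the rates, put $z=q_{c+1}$, and note that $Q$ is convex with $Q(0)=0$. The midpoint of $I_c$ is at least $3z/2$, and the left endpoint of $I_{c+1}$ is at most $z/2$. Hence
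$$r_c\ge Q(3z/2)\ge\tfrac32Q(z),\qquad r_{c+1}\le\tfrac12\big(Q(z/2)+Q(z)\big)\le\tfrac34Q(z).$$

For the lower tail bound, (3) gives $q_{c+1}(t)\ge s_c(t)/2\ge\frac14\int_0^tq_c^2$. Define $a_c=2^{-c-4}q_c(1-2^{-c})$. Integrating over $[1-2^{-c},1-2^{-c-1}]$ shows that $a_{c+1}\ge a_c^2$. Since $a_1\ge2^{-7}$, we get $q_c(1)\ge2^{-7\cdot2^{c-1}}\ge\exp(-2^{c+2})$. ∎

### 5.2 Non-amortized Guarantee

**Theorem 5.2.** *For every instance and every hindsight matching with marginals $x_{ev}$, there is an online algorithm such that:*

1. *Its marginals are exactly $x_{ev}$.*
2. *There are independent $Z_v\sim\mathrm{Sol}$ with $L_v\le Z_v$ for all bins $v$.*
3. *For every bin $v$ and every set of types $S$,*
$$L_v(S)\le_{\mathrm{cx}}\mathrm{Sol}\Big(\sum_{e\in S}x_{ev}\Big).$$

*Proof.* Run Sample-and-Pad with the flow rule from Lemma 3.1. Theorem 4.2 gives parts 1 and 2.

Part 3 needs a further argument, because the real balls could be concentrated on outcomes with large counters. Fix $v$ and $S$. Let $L(t)$ count the balls with types in $S$ that enter $v$ by time $t$. Put
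$$W=\sum_{e\in S}W_{ev},\qquad x=\sum_{e\in S}x_{ev}\le1,\qquad u_c(t)=\mathbf E(L(t)-c)^+.$$
Let $\delta_c=u_c-xs_c$. Theorem 4.2 gives $\delta_0\equiv0$. We must show that $\delta_c(1)\le0$ for all $c\ge1$.

Fix $c\ge1$ and a time $t$, and let $\varphi(j)=r_j\mathbf 1_{j\ge c}$. Since $L\le Z_v$, we have $W\le r_{Z_v}\le r_L$. Therefore
$$u_c'=\mathbf E[W\mathbf 1_{L\ge c}]\le\mathbf E\varphi(L),\qquad s_c'=\mathbf E\varphi(Z).$$
Expanding $\varphi$ by its second differences gives
$$\varphi(j)=r_c(j-c+1)^+-(2r_c-r_{c+1})(j-c)^++\sum_{i>c}(r_{i-1}-2r_i+r_{i+1})(j-i)^+.$$
It follows that, for almost every $t$,
$$\delta_c'\le r_c\delta_{c-1}-(2r_c-r_{c+1})\delta_c+\sum_{i>c}(r_{i-1}-2r_i+r_{i+1})\delta_i.\tag{4}$$
By Lemma 5.1, the coefficients in the last sum are non-negative. Their total is $r_c-r_{c+1}$.

Let $\Delta(t)=\sup_{i\ge0}\delta_i(t)$, which lies in $[0,1]$. Whenever $\delta_c>0$, inequality (4) gives $\delta_c'\le2r_c\Delta\le6\Delta$. Thus $\delta_c(t)^+\le6\int_0^t\Delta$ for every $c$, and so $\Delta(t)\le6\int_0^t\Delta$. Grönwall's inequality yields $\Delta\equiv0$. ∎

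**Example** (Display Ads). Apply part 3 to the concave function $\min\{L,1\}$. Bin $v$ receives a ball from $S$ with probability at least $(1-\mathrm e^{1-\mathrm e})\sum_{e\in S}x_{ev}$. Let $S$ be the types of weight at least $w$ at $v$, and integrate over $w$. This recovers the ratio of [1].

### 5.3 Optimality

In the *soliton instance*, balls arrive at total rate $n$. Each draws $k\ge2$ with probability $\frac1{k(k-1)}$, and then draws $k$ uniform bins with replacement. For any set of $zn$ bins, the balls with all their choices in that set have total rate $n\beta(z)$.

Chierichetti et al. [6] used this degree distribution for matching. We show that it is extremal at every load level.

**Theorem 5.3.** *On the soliton instance:*

1. *A hindsight matching skips at most $2\sqrt n$ balls in expectation.*
2. *Every online algorithm that skips at most $\varepsilon n$ balls in expectation satisfies, for all integers $c\ge0$,*
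$$\frac1n\sum_v\mathbf E(L_v-c)^+\ge\mathbf E(\mathrm{Sol}-c)^+-\varepsilon.$$

*Consequently, if Theorem 5.2 holds with a mean-one distribution $D$ in place of $\mathrm{Sol}$, then $\mathrm{Sol}\le_{\mathrm{cx}}D$.*

*Proof.* For part 1, Lemma 3.1 and the integrality of bipartite matching reduce the task to routing all but $2\sqrt n$ of the supply, in expectation, under exponential capacities.

Send each type to its incident bin of largest capacity. The bin with the $i$-th smallest capacity receives $n\int_{(i-1)/n}^{i/n}Q$. Let $Q_n$ and $H_n$ be the empirical quantile and distribution functions of the capacities. The total excess over capacity is at most
$$n\int_0^1|Q-Q_n|=n\int_0^\infty\big|H_n(y)-(1-\mathrm e^{-y})\big|\,dy.$$
The variance of $H_n(y)$ is at most $\mathrm e^{-y}/n$. Hence the expected excess is at most $2\sqrt n$.

For part 2, place the skipped balls in arbitrary incident bins. This raises the left side by at most $\varepsilon$, so we may assume that no ball is skipped. Let
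$$u_c(t)=\frac1n\sum_v\mathbf E(L_v(t)-c)^+.$$
Then $u_0=s_0=t$. For $c\ge1$, let $A_c$ be the fraction of bins with load at least $c$. A ball with all its choices among these bins increases $\sum_v(L_v-c)^+$ by one. By Jensen's inequality,
$$u_c'\ge\mathbf E\beta(A_c)\ge\beta(\mathbf EA_c)=\beta(u_{c-1}-u_c).$$
Suppose inductively that $u_{c-1}\ge s_{c-1}$. Whenever $u_c<s_c$, we have $u_c'\ge\beta(s_{c-1}-s_c)=s_c'$. Thus $(s_c-u_c)^+$ is non-increasing. It starts at zero, so $u_c\ge s_c$.

For the consequence, simulate the matching from part 1. Equal marginals give $\varepsilon\le2/\sqrt n$. Hence $\mathbf E(D-c)^+\ge\mathbf E(\mathrm{Sol}-c)^+-2/\sqrt n$, and we let $n\to\infty$. ∎

## 6 Applications in Load Balancing

All balls must now be allocated. When Sample-and-Pad skips a ball, we put it in an arbitrary incident bin without changing any counter.

### 6.1 Maximum Load

Let $\mathrm{OPT}$ be the smallest maximum load for the realized balls. For an integer $b\ge1$, put $\theta=1+1/b$.

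**Theorem 6.1.** *If $\Pr[\mathrm{OPT}\le b]=\alpha>0$, there is an online algorithm with*
$$\mathbf E\max_vL_v\le\log_\theta\Big(1+\frac{\ln n}b\Big)+16b+2+2\ln\frac1\alpha.$$

**Theorem 6.2.** *Let $n$ be large, and let $\ell=\lceil\ln n\rceil$. For every $b\ge1$, there is an instance with at most $n$ bins and $\Pr[\mathrm{OPT}\le b]\ge1-8/\ell$ on which every online algorithm, with probability $1-o(1)$, has maximum load at least*
$$\Big\lfloor\log_\theta\frac{\ln n}{14\,b\ln\ell}\Big\rfloor.$$

**Corollary 6.3.** *Over all instances with $n$ bins, the optimal competitive ratio for the expected maximum load is $\log_2\ln n\pm O(1)$.*

We prove Theorem 6.1 here and defer the other two proofs to Appendix B. The first step turns a positive probability of success into a bound on skipped balls that does not depend on $n$. It uses the standard entropy computation for a Doob transform, in the spirit of Marton's transport argument [15].

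**Lemma 6.4.** *If $\Pr[\mathrm{OPT}\le b]=\alpha>0$, then the instance with rates $\lambda/2$ has a hindsight allocation with capacity $b$ that skips at most $\ln(1/\alpha)$ balls in expectation.*

*Proof.* Let $\mathcal A$ be the finite, downward-closed set of count vectors that fit within capacity $b$. Let $h(t,m)$ be the probability that $m$ plus the arrivals during $(t,1]$, at rates $\lambda$, lies in $\mathcal A$. For $m\in\mathcal A$, this is at least $\exp(-\sum_e\lambda_e)$.

Give every ball an independent uniform label in $[0,1]$. Let $m$ count the balls accepted so far. Accept a ball of type $e$ at time $t$ if its label is below
$$\rho_e=h(t,m+\mathbf 1_e)/h(t,m)\in[0,1].$$
The accepted counts stay in $\mathcal A$. The backward equation for $h$ gives $\partial_t\ln h=\sum_e\lambda_e(1-\rho_e)$. Along the process, $h$ starts at $\alpha$ and ends at $1$. Dynkin's formula therefore yields
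$$\ln\frac1\alpha=\mathbf E\int_0^1\sum_e\lambda_e(1-\rho_e+\rho_e\ln\rho_e)\,dt\ \ge\ \mathbf E\int_0^1\sum_e\lambda_e\big(\tfrac12-\rho_e\big)^+dt.$$
The inequality holds because $1-\rho+\rho\ln\rho\ge0$ and $\rho\ln\rho\ge-\frac12$.

The balls with labels at most $\frac12$ form the instance with rates $\lambda/2$. The accepted ones among them fit within capacity $b$. The last integral is the expected number of the others. ∎

**Lemma 6.5.** *Consider the $\mathrm{Gamma}(b)$ profile, an integer horizon $\tau\ge1$, and $c_0=8\tau b$. Then $q_{c_0+j}(\tau)\le\exp(-c_0\theta^j)$ for all $j\ge0$.*

*Proof.* Convexity gives $\beta(z)\le bz$. We also claim that $\beta(z)\le2bz^\theta$. This follows from the first bound if $z^{1/b}\ge\frac12$. Otherwise, the inequality $\Pr[\mathrm{Gamma}(b)\le y]\ge(1-\mathrm e^{-y/b})^b$ gives
$$Q(z)\le-b\ln(1-z^{1/b})\le2bz^{1/b},$$
and we use $\beta(z)\le zQ(z)$.

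By (3), $q_{c+1}(t)\le\int_0^t\beta(q_c)$. The first bound on $\beta$ gives $q_c(t)\le(bt)^c/c!$. In particular, $q_{c_0}(t)\le\mathrm e^{-c_0}(t/\tau)^{c_0}$.

If $q_c(t)\le B(t/\tau)^{c_0}$ on $[0,\tau]$, then the second bound gives
$$q_{c+1}(t)\le2bB^\theta\int_0^t(t'/\tau)^{c_0}dt'\le B^\theta(t/\tau)^{c_0}.$$
Induction completes the proof. ∎

*Proof of Theorem 6.1.* Rescale time so that balls arrive at rates $\lambda/2$ during $[0,2]$. Run Sample-and-Pad with the flow rule from Lemmas 6.4 and 3.1. It skips at most $2\ln(1/\alpha)$ balls in expectation, and each of these raises the maximum load by at most one.

Let $j_0=\lceil\log_\theta(1+\ln n/b)\rceil$. For $i\ge0$,
$$b\theta^{j_0+i}\ge(b+\ln n)(1+i/b)\ge\ln n+i.$$
By Lemma 6.5 and a union bound, the largest counter reaches $16b+j_0+i$ with probability at most $\mathrm e^{-i}$. Its expectation is therefore at most $16b+j_0+1$. ∎

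### 6.2 Norms of the Loads

**Theorem 6.6.** *Consider any hindsight allocation of all balls, with loads $K_v$. For every $p\ge1$ and $\varepsilon>0$, an online algorithm satisfies, for every bin $v$,*
$$\|L_v\|_p\le(\log_2p+3)\,\|K_v\|_p+\varepsilon.$$
*For $p\ge16$, no online algorithm has a competitive ratio below $\log_2p-\log_2\log_2p-5$ for the objective $(\mathbf E\sum_vL_v^p)^{1/p}$.*

*Proof.* Split every bin into $M$ slots. Assign its $k$-th hindsight ball to slot $k$, and skip any balls beyond the $M$-th. Apply Theorem 5.2 to this hindsight matching.

Let $T$ be the total number of balls, and let $R\le T$ be the number skipped online. Equal marginals give $\mathbf ER\le\mathbf E(T-M)^+$. By Cauchy–Schwarz, $\mathbf ER^p\le(\mathbf ER\cdot\mathbf ET^{2p-1})^{1/2}$. Hence $\|R\|_p\le\varepsilon$ for large $M$.

Fix a bin $v$. Write $x_k=\Pr[K_v\ge k]$ and $q_c=q_c(1)$. Let $\xi$ be uniform on $[0,1]$. The load of slot $k$ is below $\sum_{c\ge1}\mathbf 1_{\xi<q_cx_k}\sim\mathrm{Sol}(x_k)$ in convex order. By Fact 2.1, the total load of the slots is below
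$$\sum_{c\ge1}Y_c,\qquad\text{where}\quad Y_c=\sum_{k\le M}\mathbf 1_{\xi<q_cx_k}.$$
Since $\Pr[Y_c\ge k]\le q_cx_k$, we have $\|Y_c\|_p\le q_c^{1/p}\|K_v\|_p$.

It remains to bound $\sum_cq_c^{1/p}$. The terms with $c\le\log_2p+2$ are each at most $1$. By Lemma 5.1, the remaining terms sum to at most $\sum_{i\ge0}\exp(-2^i)<1$. Minkowski's inequality now proves the upper bound.

For the lower bound, use the soliton instance. By Theorem 5.3, every online algorithm has $\mathbf E\sum_vL_v^p\ge n\|\mathrm{Sol}\|_p^p$.

In hindsight, give every ball a uniformly random incident bin as a fallback, and use it if a maximum matching skips the ball. The number $T_v$ of balls with fallback $v$ is $\mathrm{Poisson}(1)$. In expectation, at most $2\sqrt n$ bins are used as fallbacks, and each such bin has load at most $1+T_v$. By Cauchy–Schwarz, $\mathbf E\sum_vK_v^p\le n+O_p(n^{3/4})$. The competitive ratio is therefore at least $\|\mathrm{Sol}\|_p$.

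Finally, take $c=\lfloor\log_2(p/\log_2p)\rfloor$. Lemma 5.1 gives $\|\mathrm{Sol}\|_p\ge c\exp(-4/\log_2p)\ge c-4$. ∎

The same instance gives a lower bound for the completion time problem of [10], even with unit jobs. Its competitive ratio is at least $\mathbf E(\mathrm{Sol}^2+\mathrm{Sol})/2\ge1+\mathrm e^{1-\mathrm e}>1.179$.

## 7 Discussion

### 7.1 Hypergraphs with Small Codegrees

Theorem 4.2 also gives bounds in terms of local parameters, as in [10]. Let $|e|$ be the number of choices of type $e$, and let $\lambda_{uv}$ be the total rate of types incident to both $u$ and $v$. Take
$$Q_v(z)=\sum_{e\sim v}\lambda_ez^{|e|-1}.$$
Send each type to its incident bin of highest rank, and scale down any inflow that exceeds $Q_v(U_v)$.

Given $U_v$, the unscaled inflow of $v$ has mean $Q_v(U_v)$. By bounded differences, its conditional variance is at most $\frac14\sum_{u\ne v}\lambda_{uv}^2$. The expected excess is at most half the standard deviation, so
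$$\mathbf E[Z_v(1)-L_v]\le\tfrac14\Big(\sum_{u\ne v}\lambda_{uv}^2\Big)^{1/2}.$$
On a $d$-regular graph with edge rates $2/d$, the counters follow the classical two-choice fluid limit. Every bin is then nonempty with probability at least $\tanh(1)-1/(2\sqrt d)$. For large $d$, this exceeds the degree-only bound $1-2/\mathrm e^2$ of [10], with no connectivity assumption.

### 7.2 A Fixed Number of Balls

Theorem 6.1 extends to $T$ independent balls from a known distribution $\mu$, with additive term $O(b+\ln(1/\alpha))$.

The Poisson instance with rates $T\mu/2$ fits within capacity $b$ with probability at least $\alpha/2$. Apply Lemma 6.4, and run Sample-and-Pad with rates $T\mu/4$ during $[0,8]$, giving the balls simulated Poisson arrival times. The expected number of balls left after time $8$ is $\mathbf E(T-\mathrm{Poisson}(2T))^+\le\frac12$. Lemma 6.5 with $\tau=8$ gives the claim. Hence the upper bound in Corollary 6.3 also holds in the model of [4].

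### 7.3 Implementation

When the hindsight rule maximizes a linear objective, Lemma 3.1 lets us take $F(U)$ to be an optimal flow for that objective. Each arrival then needs one sample and one flow computation.

Dummy balls can be generated in the same way. Propose them at rate $r_{v,Z_v}$, and sample ranks with the density of $U_v$ on its interval proportional to $Q_v$. Accept with probability $1-\sum_eF_{ev}(U)/Q_v(U_v)$. We do not analyze the numerical precision needed to solve (2).

## A Deferred Proof from Section 3

*Proof of Lemma 3.1.* Add a root to the incidence graph on $E\cup V$, and join it to every node by an edge representing that node's slack variable. The bases of the linear program are the spanning trees of this graph.

For a tree $\mathsf T$, let $\mathsf T_i$ be the subtree rooted at node $i$. In the basic solution, the edge from a node to its parent has value
$$s(\mathsf T_e)-\kappa(\mathsf T_e)\ \text{ at a type }e,\qquad\kappa(\mathsf T_v)-s(\mathsf T_v)\ \text{ at a bin }v.\tag{5}$$

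Call $a$ *generic* if, for every tree, all non-tree edges have nonzero reduced costs. This excludes finitely many hyperplanes. By continuity, it suffices to prove part 1 for generic $a$.

Let $\mathcal T_a$ be the set of dual-feasible trees. If none of the values in (5) vanishes, exactly one tree in $\mathcal T_a$ is primal feasible. Indeed, an optimal basis exists, nonzero reduced costs make the optimum unique, and its support determines the tree.

**Two experiments.** Let $y_i$ denote the values (5) for $(\lambda,X)$. Almost surely none vanishes, so exactly one tree in $\mathcal T_a$ has all $y_i>0$.

Let $n_i$ denote the values for $(N,b\mathbf 1)$. Perturb every supply by $\eta\in(0,1/|E|)$. This shows that exactly one tree in $\mathcal T_a$ has $n_e\ge0$ at all types and $n_v\ge1$ at all bins. In each experiment, call that tree *selected*.

**The selected trees have the same distribution.** Fix a tree. Let $A_i$ be the event that the conditions on the $n$-values hold throughout $\mathsf T_i$. Define $B_i$ likewise for the $y$-values. We prove from the leaves upward that, for every bounded measurable $g$,
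$$\begin{aligned}\mathbf E[g(n_e);A_e]&=\mathbf E[g(\mathrm{Poisson}(y_e));B_e],\\ \mathbf E[g(y_v);B_v]&=\mathbf E[g(\mathrm{Gamma}(n_v));A_v].\end{aligned}\tag{6}$$
The subtrees of a node's children are independent. By induction, their events have equal probabilities in the two experiments, so we may condition on these events. Let $\Pi$ be an independent unit-rate Poisson counting process with arrival times $S_1<S_2<\cdots$, and let $S_0=0$.

- *At a type $e$*, let $D$ be the sum of the children's $n$-values. By induction, the sum of their $y$-values is distributed as $S_D$. We may therefore realize $n_e=\Pi(\lambda_e)-D$ and $y_e=\lambda_e-S_D$. Almost surely, $n_e\ge0$ if and only if $y_e>0$. On this event, the strong Markov property gives $n_e\sim\mathrm{Poisson}(y_e)$ given $y_e$.
- *At a bin $v$*, let $Y$ be the sum of the children's $y$-values. The sum of their $n$-values is distributed as $\Pi(Y)$. We may realize $n_v=b-\Pi(Y)$ and $y_v=S_b-Y$. Then $n_v\ge1$ if and only if $y_v>0$. On this event, $y_v\sim\mathrm{Gamma}(n_v)$ given $n_v$.

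This proves (6). Taking $g=1$ and multiplying over the children of the root shows that each tree is selected with the same probability in both experiments.

**Part 1.** The objective value of a tree's basic solution is linear in $(s,\kappa)$. Let $\pi_e(\mathsf T)$ be the coefficient of $s_e$. In the continuous experiment, dominated convergence gives
$$\frac{\partial}{\partial\lambda_e}\mathbf E\,G_a(\lambda,X)=\mathbf E\,\pi_e(\text{selected tree}).$$
In the discrete experiment, one extra ball does not decrease the value at any type, and decreases the value at each bin by at most one. The selected tree thus stays feasible, and hence optimal. Therefore
$$\frac{\partial}{\partial\lambda_e}\mathbf E\,G_a(N,b\mathbf 1)=\mathbf E\big[G_a(N+\mathbf 1_e,b\mathbf 1)-G_a(N,b\mathbf 1)\big]=\mathbf E\,\pi_e(\text{selected tree}).$$
The two gradients agree, and both expectations tend to zero as $\lambda\to0$. This proves part 1.

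**Part 2.** For generic $a$, let $F^a$ be the optimal flow rule, with $X_v=Q(U_v)$. It depends on $a$ only through $\mathcal T_a$, so there are finitely many such rules.

Let $x$ be the marginals of a hindsight allocation with capacity $b$. If $x$ were outside the convex hull of the vectors $\mathbf EF^a$, some generic $a$ would strictly separate it from that hull. This contradicts
$$\langle a,x\rangle\le\mathbf E\,G_a(N,b\mathbf 1)=\langle a,\mathbf EF^a\rangle.$$
Hence a convex combination of the rules $F^a$ has marginals $x$. ∎

## B Deferred Proofs from Section 6

Both lower bounds use layered induction, as introduced in [2].

### B.1 Proof of Theorem 6.2

Let $J$ be the claimed bound, and assume $J\ge1$. Since $\log_\theta y\le2by$, we have $J\le\ell$. Set $m=\lfloor n/2\rfloor$, and define
$$x_1=1,\qquad\varepsilon_j=\tfrac16\big(x_j/\ell^5\big)^{1/b},\qquad x_{j+1}=\frac{x_j\varepsilon_j}{8\ell}.$$
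For $\ell\ge48$, we have $\ln(1/x_{j+1})\le\theta\ln(1/x_j)+7\ln\ell$. Thus $\ln(1/x_{J+1})\le7b\theta^J\ln\ell$, which gives $x_{J+1}\ge n^{-1/2}$.

The instance has $m$ *main* bins and, for each $j\le J$, a *pool* $P_j$ of $\lceil mx_{j+1}/\ell^2\rceil$ further bins. This uses at most $n$ bins. For each main bin $v$, balls of *class* $j$ arrive at rate $\varepsilon_j$ and are incident to $\{v\}\cup P_j$.

**Hindsight.** Each main bin keeps its $b$ balls of highest class and sends the rest to their pools. A ball of class $j$ is sent only if its main bin has $b$ other balls of class at least $j$.

Since $\varepsilon_{i+1}\le\mathrm e^{-1/b}\varepsilon_i$, such balls have total rate at most $2b\varepsilon_j$. The probability of having $b$ of them is at most
$$\frac{(2b\varepsilon_j)^b}{b!}\le(6\varepsilon_j)^b=\frac{x_j}{\ell^5}.$$
Pool $P_j$ therefore receives at most $m\varepsilon_jx_j/\ell^5=8mx_{j+1}/\ell^4$ balls in expectation. By Markov's inequality, it receives more balls than it has bins with probability at most $8/\ell^2$. A union bound gives $\Pr[\mathrm{OPT}\le b]\ge1-8/\ell$.

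**Online.** Consider $J$ consecutive phases of length $1/\ell$. Suppose that at least $mx_j$ main bins have load at least $j-1$ when phase $j$ starts. This holds for $j=1$.

Each of these bins independently sees a ball of class $j$ during the phase with probability at least $\varepsilon_j/(2\ell)$. By a Chernoff bound, at least $2mx_{j+1}$ of them do, except with probability $\exp(-\Omega(\sqrt n))$.

Unless some pool bin reaches load $J$, the pool absorbs at most $J|P_j|\le mx_{j+1}$ balls. Hence at least $mx_{j+1}$ main bins reach load $j$. After $J$ phases, some bin has load at least $J$. ∎

### B.2 Proof of Corollary 6.3

**Upper bound.** Let $\mu=\mathbf E\,\mathrm{OPT}$ and $\Lambda=\sum_e\lambda_e$.

If $\mu\ge1.9$, take $b=\lfloor1.1\mu\rfloor$. Markov's inequality gives $\alpha\ge1/11$. Moreover,
$$\frac1{\ln\theta}\le b+\frac12\le1.37\mu\le\frac{\mu}{\ln2}.$$
Theorem 6.1 then gives the ratio $\log_2(1+\ln n)+O(1)$.

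If $\mu<1.9$, take $b=1$, so that $\alpha\ge0.05$. The expected maximum load is at most $B=\log_2(1+\ln n)+O(1)$, and it is also at most $\Lambda$. Since $\mu\ge1-\mathrm e^{-\Lambda}\ge\Lambda/(1+\Lambda)$, the ratio is at most $\min\{B,\Lambda\}(1+1/\Lambda)\le B+1$.

**Lower bound.** Take the complete graph with rate $1/(2n)$ on every edge.

If no component of the realized multigraph has more edges than vertices, then $\mathrm{OPT}\le1$. Otherwise, it contains a path with two further edges, each joining an end of the path to a vertex on it. The expected number of such structures is at most $\sum_kn^kk^2(2n)^{-k-1}=O(1/n)$. Also, $\mathrm{OPT}$ never exceeds the maximum degree, whose second moment is $O(\log^2n)$. Hence $\mathbf E\,\mathrm{OPT}\le1+O(\log n/\sqrt n)$.

Let phase $j$ have length $2^{-j}$. Put $x_1=1$ and $x_{j+1}=2^{-j-6}x_j^2$. The quantity $2^{-j-7}x_j$ is squared at each step, so $x_j\ge2^{-2^{j+2}}$. For $J=\lfloor\log_2\ln n\rfloor-4$, this gives $x_{J+1}\ge n^{-1/2}$.

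Suppose that $s\ge x_jn$ bins have load at least $j-1$ at the start of phase $j\le J$. The pairs among them that arrive during the phase form a random graph with edge probability $\rho\in[2^{-j-2}/n,\,1/(4n)]$. Its number of isolated edges has mean
$$\nu=\binom s2\rho(1-\rho)^{2(s-2)}\ge2x_{j+1}n.$$
The variance is at most $\nu+\nu^2((1-\rho)^{-4}-1)=O(\nu)$.

With probability $1-O(n^{-1/2})$, there are therefore at least $x_{j+1}n$ isolated edges. Each forces a distinct bin to have load at least $j$. Every online algorithm thus reaches load $J$ with probability $1-O(J/\sqrt n)$, and its competitive ratio is at least $J-o(1)$. ∎
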